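# Transfer of Plancherel measures and Lusztig's conjecture on the parameters of Hecke algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Lusztig's conjecture that the parameters of the affine Hecke algebra of any Bernstein block are those of unipotent blocks. There is no restriction on the group or on the residual characteristic. We also prove that the reducibility points of supercuspidal representations of maximal Levi subgroups of $p$-adic groups are half-integral.

## 1. Introduction

Let $G$ be a connected reductive group over a non-archimedean local field $F$, whose residue field has order $q$ and characteristic $p$. Let $M$ be a Levi subgroup and $\sigma$ a unitary supercuspidal representation of $M(F)$. We recall the data of the associated affine Hecke algebra from [So, §1].

Let $\Sigma$ be the set of reduced relative roots $\alpha$ for which Harish-Chandra's function $\mu_\alpha$ is non-constant on the unramified twists of $\sigma$. For a suitable base point $\sigma$, fixed by the Weyl group of $\Sigma$,
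$$\mu_\alpha(\sigma\otimes\chi)=c_\alpha\prod_{\pm}\frac{(1-X^{\pm1})(1+X^{\pm1})}{(1-q_\alpha^{-1}X^{\pm1})(1+q_{\alpha*}^{-1}X^{\pm1})},\qquad X=\chi(h_\alpha).$$
The $h_\alpha$ form a root system, $q_\alpha>1$, and $q_\alpha\ge q_{\alpha*}\ge1$. One has $q_{\alpha*}>1$ only if $h_\alpha$ is short in a component of type $B_n$, $n\ge1$. The *labels* are
$$\lambda(\alpha)=\log_q(q_\alpha q_{\alpha*}),\qquad \lambda^*(\alpha)=\log_q(q_\alpha/q_{\alpha*}).$$
If $q_\alpha=q_{\alpha*}$, we replace $(h_\alpha,q_\alpha,q_{\alpha*})$ by $(2h_\alpha,q_\alpha^2,1)$. This changes neither $\mu_\alpha$ nor $\lambda(\alpha)$.

Lusztig [L1] conjectured that the labels are integers, and that on each irreducible component they agree with the labels of a unipotent block [L2]. See also [So, Conjecture A].

**Previous results.**

- Solleveld [So] proved the conjecture for the principal series of quasi-split groups, inner forms of type $A$, pure inner forms of classical groups, types $G_2,F_4,E_6,{}^3D_4$, and components of type $F_4$.
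- Ohara [Oh] proved it in depth zero, and for tamely ramified $G$ when $p$ does not divide the order of the Weyl group.
- Half-integrality of reducibility points was proved by Shahidi [Sh] for generic $\sigma$, and by Mœglin [Mœ] for groups accessible by twisted endoscopy.

This left open the groups of types $E_7$ and $E_8$ and the quaternionic unitary groups, in small residual characteristic.

**Theorem A.** *Let $F$ have characteristic $0$, let $M$ be maximal, and let $\tilde\alpha$ be Shahidi's fundamental weight. If the representation induced from $\sigma_{s\tilde\alpha}$ is reducible and $s$ is real, then $2s\in\mathbb Z$. More precisely, the numbers $x,y$ of §2.1 satisfy $2y\in\mathbb Z$ and $x-y\in\mathbb Z$.*

**Theorem B.** *For all $F,G,M,\sigma$, the labels are integers. On each irreducible component they are a common positive integer multiple of an entry of the following table.*

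| Type | Labels |
|---|---|
| rank one | any integers $(\lambda,\lambda^*)$ |
| simply laced, rank $\ge2$ | $1$ |
| $B_n$, $C_n$ | $1$ or $2$ on $\pm e_i\pm e_j$; any integers on the other roots |
| $F_4$ | (long, short) $=(1,1),(2,1),(1,2),(4,1)$ |
| $G_2$ | (long, short) $=(1,1),(3,1),(1,3),(9,1)$ |
| $B_2$ | long $3$; short $(\lambda,\lambda^*)=(3,1)$ |
| $B_3$ | long $4$; short $(\lambda,\lambda^*)=(1,1)$ |

*Hence Lusztig's conjecture holds.*

The first five rows are the unipotent labels displayed in [So, Table 1]. The last two belong to the unipotent blocks of $F_4$ and $E_7$ attached to parahorics of types $B_2$ and $D_4$ [L2]. The common multiple corresponds to unramified restriction of scalars.

**Method.** Choiy and Goldberg [CG] locate the zeros of Plancherel measures on inner forms of $SL_n$. They use the invariance of these measures under Jacquet–Langlands transfer and under restriction to subgroups with the same derived group. We apply this idea to the poles, and add two further transfers: endoscopy and base change. Only weak global transfers are needed. They reduce Theorem A to supercuspidals with stable character, which we treat by a local argument. We do not use the endoscopic classification for classical groups.

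Several other ideas are borrowed. The global comparison of Plancherel measures goes back to Shahidi [Sh] and Muić–Savin [MS]. The auxiliary groups of §2 come from [Sh] and [A3]. Detecting reducibility through Jacquet modules of endoscopic transfers is Mœglin's method [Mœ]. Repeated base change is an idea of Henniart; see [Har].

By [So, Theorem D], Theorem B reduces to characteristic $0$, which we assume from now on.

## 2. Plancherel divisors

Write $[\pm x]=[x]+[-x]$. Define an operator on divisors by $\Delta[u]=2[u]-[u+1]-[u-1]$. It is injective on divisors of finite support.

For any irreducible $\pi$, the function $\mu^G(\pi)$ is, up to a constant, the inverse of the composite of the two opposite standard intertwining operators [W2]. We use three standard facts.

- **(μ1)** If $\pi$ is a subquotient of a representation induced from an irreducible $\pi_0$ on $M_0\subset M$, then $\mu^G(\pi)$ is the product of the $\mu_\alpha(\pi_0)$ over the positive reduced roots outside $M$.
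- **(μ2)** $\mu$ is unchanged by $G_{\rm ad}(F)$-conjugation. It is also unchanged when one pulls back along a homomorphism inducing an isomorphism of adjoint groups and takes a constituent.
- **(μ3)** (Harish-Chandra, Silberger [Si].) For $M$ maximal and $\sigma$ unitary supercuspidal, the divisor of $\mu$ on the real axis is $2[0]-[\pm x]$ for some $x\ge0$. There is a positive reducibility point exactly when $x>0$, and it is $x$. In that case the relative Weyl group has a non-trivial element, which fixes $\sigma$.

### 2.1. Definition

Let $\Gamma$ be the Galois group and $Z_M=(Z(\hat M)^\Gamma)^\circ$. Then $X^*(Z_M)$ is a lattice in $\mathfrak a_M$. For a non-zero weight $\gamma$ of $Z_M$ on $\operatorname{Lie}\hat G$, let $r_\gamma$ be the representation of ${}^LM$ on the weight space. If $M$ is maximal, the positive weights are $\beta,2\beta,\dots$, with $\langle\tilde\alpha,\beta\rangle=1$.

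Let $\hat G_\gamma\supset\hat M$ be the connected subgroup whose roots are those restricting into $\mathbb Z\gamma$. Let $G_\gamma$ be the simply connected group dual to its adjoint group, twisted by the cocycle that defines $(G,M)$ from its quasi-split form. This twist makes sense because the roots of $G_\gamma$ are roots of $G$. The group $G_\gamma$ has a maximal Levi subgroup $M_\gamma$ with a natural map $M_\gamma\to M$.

The action of $\Gamma$ preserves a pinning of $\hat G_\gamma$ up to signs. These signs form a cocycle in $Z(\hat M_\gamma)$, and so give a character $\chi_\gamma$ of $M_\gamma(F)$ with $\chi_\gamma^2=1$. It is trivial if $\gamma$ is indivisible or if $\Gamma$ acts trivially.

Let $\pi_\gamma$ be a constituent of the pull-back of $\pi$, twisted by $\chi_\gamma$. Let $\varpi_\gamma$ be the rational character of $M_\gamma$ with $\langle\varpi_\gamma,\gamma\rangle=1$. Put
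$$\mu_\gamma(\pi,s)=\mu^{G_\gamma}(\pi_\gamma\otimes|\varpi_\gamma|^s).$$
This has period $2\pi i/\log q$. Define divisors $D(\pi,r_\gamma)$ on $\mathbb C$ by descending induction from
$$\operatorname{ord}_s\mu_\gamma(\pi,\cdot)=\sum_{j\ge1}D(\pi,r_{j\gamma})(js).\tag{1}$$
Twisting $\pi_\gamma$ by $\eta\circ\varpi_\gamma$ defines $D(\pi,r_\gamma\otimes\eta)$ for a character $\eta$ of $F^\times$. In the situation of (μ1),
$$D(\pi,r_\gamma)=\sum_{\gamma_0|_{Z_M}=\gamma}D(\pi_0,r_{\gamma_0}),\tag{2}$$
because the right side also satisfies (1).

For $\sigma$ unitary supercuspidal, let $x_\gamma$ be the number attached to $\mu_\gamma$ by (μ3). Put $y_\gamma=x_{2\gamma}/2$, or $0$ if $2\gamma$ is not a weight. In Theorem A, $x=x_\beta$ and $y=y_\beta$.

**Lemma 1.** *(a) If $x_\gamma>0$, the reflection $s_\gamma$ satisfies $s_\gamma b-b\in\mathbb Z\gamma$ for all $b\in X^*(Z_M)$.*

*(b) We have $y_{2\gamma}=0$, and $D(\sigma,r_\gamma)=[\pm y_\gamma]-[\pm x_\gamma]$ on $\mathbb R$.*

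*Proof.* By (μ3), $s_\gamma$ is induced by the Weyl group of $\hat G_\gamma$, whose root lattice restricts into $\mathbb Z\gamma$. This gives (a). If $x_{j\gamma}>0$, then (a) with $b=\gamma$ gives $2\gamma\in\mathbb Zj\gamma$, so $j\le2$. Now (b) follows from (1). ∎

For split $M$, call a representation $r$ of $\hat M$ an *LS representation* if $r=r_\beta\circ\hat\iota$. Here $L$ is a maximal Levi subgroup of a split simply connected group, and $\iota:L\to M$ induces an isomorphism of adjoint groups. We define $D(\pi,r)$, $x$ and $y$ by pull-back, and extend $D$ additively to sums. The following remark will be used twice.

**(R)** Suppose $\hat H=Z_{\hat M}(s)^\circ\ne\hat M$ has the same semisimple rank as $\hat M$. Then each eigenspace of $s$ on $r$ is an LS representation of $H$, with an ambient group having fewer roots. Indeed, for the eigenvalue $\zeta$, choose $z\in Z_L$ with $\beta(z)=\zeta^{-1}$ and take the connected centralizer of $\hat\iota(s)z$.

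### 2.2. Global comparison

All number fields below have a single place $v$ above $p$. By Krasner's lemma every $F$ is the completion of such a field.

**Lemma 2.** *Let $\Pi_j$ be finitely many automorphic representations of Levi subgroups over such fields, let $r_j$ be representations as in §2.1, and let $n_j\in\mathbb Z$. Suppose that $\prod_jL(s,\Pi_j,r_j)^{n_j}$ has trivial Euler factor at almost all rational primes. Then $\sum_jn_jD(\Pi_{j,v},r_j)=0$.*

*Proof.* By (2) we may assume the $\Pi_j$ cuspidal. Put
$$\Lambda_\gamma(s)=L^S(s,\Pi,r_\gamma)/L^S(1+s,\Pi,r_\gamma).$$
Pull cusp forms back to $M_\gamma$ and twist by the global $\chi_\gamma$. By Langlands' computation, the global intertwining operator for $G_\gamma$ is $\prod_j\Lambda_{j\gamma}(js)$ times the local operators at $S$. By descending induction, each $\Lambda_\gamma$ is meromorphic. The functional equation of the global operator gives
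$$\prod_j\Lambda_{j\gamma}(js)\Lambda_{-j\gamma}(-js)=c\prod_{w\in S}\mu_\gamma(\Pi_w,s).$$
Thus the divisor of $\Lambda_\gamma(s)\Lambda_{-\gamma}(-s)$ is $\sum_{w\in S}D(\Pi_w,r_\gamma)$, where (1) is used at every place.

The hypothesis also holds for the dual representations. Therefore $\sum_\ell E_\ell=0$, where $E_\ell$ collects the terms above $\ell$, and $\ell$ runs over finitely many places of $\mathbb Q$.

The divisor $E_\infty$ comes from gamma functions, so it lies on finitely many horizontal lines. For finite $\ell$, the divisor $E_\ell$ is a finite combination of vertical progressions of step $2\pi i/\log\ell$. A progression for $p$ meets each such line, and each progression for $\ell\ne p$, at most once. Hence $E_p=0$. ∎

Every supercuspidal is a local component of a cuspidal representation. So $D(\pi,r)$ depends on $r$ and not on the way $r$ is realized. **From now on all divisors are restricted to $\mathbb R$.** Unramified twists recover the other horizontal lines.

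### 2.3. Known cases

For a semisimple representation $\varphi$ of $W_F$, let $\varepsilon(\varphi)$ be the divisor whose coefficient at $u$ is the multiplicity of $|\cdot|^{-u}$ in $\varphi$. We write $S_d$ both for $\bigoplus_{j=0}^{d-1}|\cdot|^{(d-1)/2-j}$ and for its divisor.

Let $M$ be split with all factors of type $A$. An irreducible $\pi$ has a semisimple parameter $\varphi:W_F\to\hat M$. To obtain it, pull back to a $z$-extension and extend to a product of general linear groups. Then
$$D(\pi,r)=\Delta\varepsilon(r\circ\varphi)\tag{3}$$
when $r$ is, up to duals and twists, one of
$$\mathrm{std}_l\otimes\mathrm{std}_m,\qquad \textstyle\bigwedge^2\mathrm{std}_m,\qquad \mathrm{std}_2\otimes\mathrm{std}_2\otimes\mathrm{std}_m,\qquad \bigwedge^2\mathrm{std}_4\otimes\mathrm{std}_m.$$
The first two cases follow from [Sh], [HT] and [He2]. The last two follow from the first, Lemma 2, and the strong functorial lifts of [Ra], [Ki] and [He1].

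**Lemma 3.** *Let $M$ be split, with connected centre and simply connected derived group. Let $V$ be an irreducible representation of $\hat M$ that is the standard representation of one classical factor. For supercuspidal $\sigma$ there is a unique semisimple $\varphi_V(\sigma)$, of dimension $\dim V$, such that*
$$D(\sigma\times\tau,V\otimes\mathrm{std}_m)=\Delta\varepsilon(\varphi_V(\sigma)\otimes\varphi_\tau)$$
*for every supercuspidal $\tau$ of every $GL_m(F)$. It is the semisimple parameter at $v$ of any weak lift to $GL(V)$ of any cuspidal globalization of $\sigma$.*

*Proof.* Every cuspidal representation of a split symplectic or general spin group has a weak lift to the general linear group [CFK]. After pull-back to the classical factor, this gives a weak lift through $V$. Lemma 2 and (3) give the formula. Uniqueness follows from the injectivity of $\Delta$. ∎

## 3. Three transfers

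We call $\sigma$ *stable* if its character is a stable distribution.

**Proposition 4.** *Let $\sigma$ be supercuspidal and $M_{\rm der}$ simply connected. In each case below there are a model of $M$ over a number field $K$, a cuspidal $\Pi$ with $\Pi_v=\sigma$, and an automorphic representation $\Pi'$ of a group $H$, whose Satake parameters match those of $\Pi$ almost everywhere.*

*(a) $G$ is absolutely simple and simply connected, and $H$ is the quasi-split inner form of $M$.*

*(b) $M$ is split with connected centre and $\sigma$ is not stable. Here $H$ is some split group as in (R).*

*(c) $G$ is split, or quasi-split as in (a), and $E/F$ is a given cyclic extension of prime degree. Here $H=M_{K'}$, where $K'/K$ is cyclic with $K'\otimes_KF=E$, and $\Pi'$ is cuspidal.*

*In (a) and (b), if $H$ is split, the parameter of $\Pi'_v$ on each factor of type $A$ has the form $\rho\otimes S_d$ with $\rho$ irreducible.*

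We call parameters $\rho\otimes S_d$ *discrete*. Matching of Satake parameters implies matching of central characters on the split centre of $M$.

*Proof.* The global models exist by Krasner's lemma, [Ko, §2] and the Grunwald–Wang theorem. We take $K'/K$ split at infinity. Fix a finite place $u\ne v$ at which $M$ and $K'$ are split. We use endoscopic transfer and the fundamental lemma for spherical Hecke algebras [W1, Ng, Ha].

*(b)* Let $f_v$ be a matrix coefficient of $\sigma^\vee$ restricted to a coset of $M(F)^1$. It is a cusp form, and only unramified twists of $\sigma$ have non-zero trace on it. Its elliptic orbital integrals on that coset are proportional to the character of $\sigma^\vee$.

Stability of an elliptic tempered character can be tested on elliptic elements [A2, Theorem 6.1]. We can therefore arrange $O^\kappa_{g_v}(f_v)\ne0$ for a strongly regular elliptic $g_v$ and some $\kappa\ne1$. Represent $\kappa$ by a $\Gamma$-invariant element $s$ of the dual torus. Since $\hat M_{\rm der}$ is simply connected, $\hat H=Z_{\hat M}(s)$ is connected. So the associated elliptic endoscopic group $H$ is split.

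By weak approximation choose a strongly $M$-regular element of $H(K)$ that is elliptic at $u$ and close at $v$ to a preimage of $g_v$. Let $g\in M(K)$ be an image of it. For $w\ne u,v$ choose $f_w$ with $O_g^\kappa(f_w)\ne0$, equal to the unit almost everywhere. Choose $f_u$ supported near the stable class of $g$, with $O^\kappa_g(f_u)\neq0$ and all other $\kappa'$-orbital integrals zero.

If the support of $f_u$ is small enough, only the stable class of $g$ contributes to the trace formula. As $g$ is elliptic at $u$, a global $\kappa'$ is determined by its localization there. The geometric side is thus a non-zero multiple of $\prod_wO^\kappa_g(f_w)$, and does not vanish.

In the stabilization of the regular elliptic terms [Ko], only $H$ contributes. Choose $f^H_u$ with regular elliptic support and $f_v^H$ cuspidal, both with orbital integrals constant on stable classes [A2, §3]. The stable and ordinary geometric sides for $H$ then coincide. The simple trace formula [A1, Theorem 7.1] gives
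$$0\ne\operatorname{tr}R_{\rm cusp}(f)=c\,I^H_{\rm disc}(f^H).$$
The equality persists when we vary the spherical components outside a finite set of places, and both sides converge absolutely [FLM]. Linear independence of Hecke characters yields $\Pi$ and $\Pi'$. An unramified twist makes $\Pi_v=\sigma$.

*(a)* Argue in the same way with $\kappa=1$, choosing $g$ directly in $M(K)$. Take $f_v(1)\ne0$. Some regular stable orbital integral of $f_v$ is then non-zero, because evaluation at $1$ is a stable distribution.

For the last assertion, extend $\Pi_v'$ as in §2.3 to a group with a direct factor $GL_m$. All $H_{\rm ad}(F)$-conjugates of $\Pi'_v$ have the same non-zero trace on $f_v^H$. So the $GL_m$-component of the extension is elliptic, and its cuspidal support is a segment.

*(c)* Restrict $f_v$, with $f_v(1)\ne0$, to the elements whose image in the induced torus $M/M_{\rm der}$ is a norm from $E$. An elliptic element with this property is a norm, and a function whose stable orbital integrals vanish off the norms is a base change transfer [La, §§2.5, 3.3]. So $f_v$ is a transfer.

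At a second split place use a supercuspidal coefficient as in (a). Take $\kappa=1$, and let $g$ be the norm of an element of $M(K')$ chosen by weak approximation. At the remaining bad finite places use matching functions supported near these two elements.

The simple twisted trace formula, its stabilization and the base change fundamental lemma ([Cl], [La, Ch. 4]) equate $\operatorname{tr}R_{\rm cusp}(f)\ne0$ with a multiple of the twisted cuspidal trace. We conclude as before. Up to an unramified twist, $\Pi_v$ is a twist of $\sigma$ by characters $\eta\circ\varpi$, with $\varpi$ rational and $\eta$ a character of $\operatorname{Gal}(E/F)$. These can be removed globally without changing the base change. ∎

## 4. Stable supercuspidal representations

**Lemma 5.** *Let $G$ be split and $\sigma$ unitary, supercuspidal and stable. Let $z\in Z_M$. Suppose that the root system of $\hat H=Z_{\hat G}(z)^\circ$ is the orthogonal union of that of $\hat M$ and a system $R$. Regard the $c\in R$ as central cocharacters of $M$, and suppose $\sigma\circ c=1$ for all of them. Let $\nu$ be half the sum of the positive roots dual to $R$.*

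*Then there is a Levi subgroup $L\supset M$ such that $\nu\in(\mathfrak a_M^L)^*$ and $\mu^L$ has a pole of order $\dim\mathfrak a_M^L$ at $\sigma_\nu$.*

The order means the number of poles minus the number of zeros of the rank-one factors.

*Proof.* Let $H$ be the split group dual to $\hat H$. Let $N\to H$ be the simply connected group with coroots $R$. Then $H(F)$ is the product of $M(F)$ and the image of $N(F)$, and their intersection is generated by the $c(F^\times)$. So $\sigma$ extends to a representation $\sigma_H$ trivial on $N(F)$.

The character of $\sigma_H$ is stable. Indeed, stable conjugation in $H$ factors into stable conjugation under $M_{\rm sc}$ and under $N$, and the latter preserves cosets of the image of $N(F)$. Let $\Theta$ be $\sigma_H$ tensored with the Steinberg representation of $N_{\rm ad}(F)$. It is a stable discrete series representation, with normalized Jacquet module $\sigma_\nu$ on $M$.

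Its endoscopic transfer $T$ to $G$ is a linear combination of tempered characters [A2, Theorem 6.2]. Normalize transfer factors to be $1$ on the split maximal torus. By [Hi, 5.6] or [Xu, Appendix C],
$$\operatorname{Jac}_MT=\sum_w\operatorname{Trans}_{M_w}^M\big(\operatorname{Jac}_{M_w}\Theta\big).$$
Here $w$ runs over Weyl double cosets, and $M_w$ is the Levi subgroup of $H$ with dual group $Z_{\hat M}(w^{-1}zw)^\circ$.

If $M_w\ne M$, the term does not contain $\sigma_\nu$, since the coefficients of a stable supercuspidal have zero transfer to proper endoscopic groups. If $M_w=M$, the transfer factor is constant, hence $1$, and the term is the character of a representation. The term $w=1$ is $\sigma_\nu$. Hence some tempered representation of $G(F)$ has cuspidal support $\sigma_\nu$.

So $\sigma_\nu$ is the cuspidal support of a discrete series representation of some $L\supset M$. Heiermann's criterion [Hei, Corollaire 8.7] says that this is equivalent to the stated condition. ∎

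**Proposition 6.** *Let $M$ be split with simply connected derived group, and let $\sigma$ be unitary, supercuspidal and stable. Let $V$ be an irreducible representation of $\hat M$ that is non-trivial on just one simple factor.*

*(a) If $V$ is an orthogonal standard representation of dimension at least $5$, or the $27$-dimensional representation of $E_6$, then $y=0$ and $x\in\{0,1\}$.*

*(b) If $V$ is a symplectic standard representation, or the $56$-dimensional representation of $E_7$, and $\sigma$ has trivial central character, then $x=y=\frac12$.*

*Proof.* Let $\xi_1,\xi_2$ be the standard cocharacters of $\mathbb G_m^2$. Adjoin to the simple coroots of $M\times\mathbb G_m^2$ the coroot $b=(\text{lowest weight of }V)+\xi_1$. In case (a), also adjoin $a=\xi_2$, joined only to $b$ in the diagram.

These coroots are part of a basis of the cocharacter lattice, so roots with the required Cartan integers exist. We obtain a split group with Levi subgroup $M\times\mathbb G_m^2$. The enlarged factor of its dual is orthogonal or $E_8$ in case (a), and symplectic or $E_8$ in case (b). Extend $\sigma$ trivially to $\mathbb G_m^2$.

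*(b)* The positive weights are $b$ and $2b$, and $r_{2b}$ has dimension one. So $y=\frac12$. Lemma 5 with $b(z)=-1$ gives a pole at $\langle\nu,b\rangle=\frac12$.

*(a)* Here $2b$ is not a weight, so $y=0$. Suppose $x>0$. Then $s_b$ fixes $\sigma$, so $\sigma$ is trivial on both $a$ and $s_ba$. Apply Lemma 5 with $a(z)=1$, and with $b(z)$ of order $2$ in the orthogonal case and $3$ in the $E_6$ case. The simple roots of $R$ are $a$ and $s_ba$. So $\langle\nu,a\rangle=1$ and $\langle\nu,b\rangle=0$. The positive weights take the following values at $\nu$.

| Case | Conjugates of $a$ | Values | Conjugates of $b$ | Values |
|---|---|---|---|---|
| orthogonal | $a,\ a+2b$ | $1,1$ | $b,\ a+b$ | $0,1$ |
| $E_6$ | $a,\ a+3b,\ 2a+3b$ | $1,1,2$ | $b,\ a+b,\ a+2b$ | $0,1,1$ |

The factors conjugate to $\mu_a$ have poles at $\pm1$. Those conjugate to $\mu_b$ have poles at $\pm x$ and a double zero at $0$.

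If $x\ne1$, the total order at $\nu$ is $2-2=0$, so $L$ is not the whole group. The only other candidate for $L$ is given by the weight orthogonal to $b$. This is $a+b$, with value $1\ne x$, or $2a+3b$, with value $2\ne1$. Neither gives a pole. Hence $x=1$. ∎

## 5. Proof of Theorem A

Let $\delta(\pi,r_\gamma)$ be the image of $D(\pi,r_\gamma)$ in $\mathbb Z[\mathbb R/\mathbb Z]$. We show that it always vanishes. By Lemma 1(b), applied to $2\beta$ and then to $\beta$, this proves Theorem A.

Choose a counterexample, over any $p$-adic field, for which $G_\gamma$ has as few roots as possible. Replace $G$ by $G_\gamma$, discard simple factors contained in $M$, and undo restriction of scalars. Then $G$ is absolutely simple, $M$ is maximal and $\gamma=\beta$.

By (2) and minimality, every counterexample with this number of roots is supercuspidal. After twisting it is unitary, and we then call it *bad*. Minimality gives $2y\in\mathbb Z$. Since $x$ or $y$ is positive, (μ3) shows that the central character has finite order. By Proposition 4(a) and Lemma 2 we may assume $G$ quasi-split.

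**Step 1: badness survives base change.** Let $E/F$ be cyclic of prime degree $\ell$, and let $\sigma_E=\Pi'_v$ be given by Proposition 4(c). Let $x_\eta,y_\eta$ belong to $r_\beta\otimes\eta$, for characters $\eta$ of $\operatorname{Gal}(E/F)$. Lemma 2 gives
$$D(\sigma_E,r_\beta)=\sum_\eta\big([\pm y_\eta]-[\pm x_\eta]\big).$$
Suppose this vanishes in $\mathbb Z[\mathbb R/\mathbb Z]$. Then every $x_\eta$ lies in $\frac12\mathbb Z$, and the sets
$$\mathcal X=\{\eta:x_\eta\notin\mathbb Z\},\qquad\mathcal Y=\{\eta:y_\eta\notin\mathbb Z\}$$
have the same size. We show that they are equal, which contradicts badness.

If $\ell=2$, then $y_\eta$ is constant, because it depends only on $\eta^2$. So $\mathcal Y$ is empty or everything, and $\mathcal X=\mathcal Y$.

Let $\ell$ be odd and $\eta\ne\eta'$. The non-trivial relative Weyl element inverts $\varpi_\beta$ and $\varpi_{2\beta}$. We apply (μ3), with isomorphisms taken up to $M_{\rm ad}(F)$-conjugacy.

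- If $x_\eta,x_{\eta'}>0$, then $\sigma_\beta$ is invariant under twisting by $(\eta/\eta')^2\circ\varpi_\beta$. Since $(\eta/\eta')^2$ generates the character group, $x_\bullet$ is constant.
- If $y_\eta,y_{\eta'}>0$, the same argument on $M_{2\beta}$ shows that $y_\bullet$ is constant.
- If $x_\eta,y_{\eta'}>0$, the same argument applies after pull-back to $M_{2\beta}$. The self-twist acquires an extra quadratic factor from $\chi_{2\beta}$, which disappears on squaring. Again $y_\bullet$ is constant.

Thus $\mathcal X$ and $\mathcal Y$ have size $0$, $1$ or $\ell$, and they cannot be different singletons. So they are equal.

It follows that $\delta(\sigma_E,r_\beta)\neq0$. By minimality $M_E$ is still maximal, and $\sigma_E$ is bad.

Finite Galois extensions of $F$ are solvable, so we may now assume $G$ split. By (μ2) we may enlarge its centre to be connected. We keep $G_{\rm der}$ simply connected and the central character of finite order.

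**Step 2: bad representations are stable.** Otherwise Proposition 4(b), Lemma 2 and (R) express $D(\sigma,r_\beta)$ as a sum of divisors for groups with fewer roots. This contradicts minimality.

**Step 3: $M$ has no classical factor.** Suppose it has one, with standard representation $V$ of dimension at least $2$. Lemma 3 and base change for $GL_m$ [AC] give
$$\varphi_V(\sigma_E)=\varphi_V(\sigma)|_{W_E}.$$
By Step 1 we may assume that $\varphi_V(\sigma)$ is a sum of characters $\chi_i|\cdot|^{u_i}$, with $\chi_i$ unitary and $u_i$ real.

Since $D(\sigma,V\otimes\chi_i^{-1})\neq0$, applying (μ3) to central characters shows that $\chi_i$ has finite order. After further base change, all $\chi_i$ and the central character are trivial. Then $D(\sigma,V)=\Delta\varepsilon$ with $\deg\varepsilon=\dim V\ge2$.

In type $A$, however, $D(\sigma,V)=0$, because $GL_m\times GL_1$ is not self-associate for $m\ge2$. In the other types, Step 2 and Proposition 6 give $\varepsilon=0$ or $[0]$. This is a contradiction.

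**Step 4.** It remains that $M$ is a torus, or that $(G,M)$ has type $(E_7,E_6)$ or $(E_8,E_7)$. The torus case is $SL_2$, where $y=0$ and $x\in\{0,1\}$. In the other cases use Step 1 to make the central character trivial. Step 2 and Proposition 6 then show that $\sigma$ is not bad. ∎

By Theorem A, whenever $y\le\frac12$ we have
$$D(\sigma,r)=\Delta\varepsilon(r),\qquad \varepsilon(r)=S_{2x-1}+S_{2x-3}+\cdots,\tag{4}$$
where the sum is over positive indices. Its degree is $x^2-y^2$.

## 6. Proof of Theorem B

### 6.1. Integrality

For $\alpha\in\Sigma$, let $\beta$ be the corresponding indivisible weight, and write $h_\alpha=t\beta$ in $\mathfrak a_M$. With our normalization, $\mu_\beta(\sigma,s)$ has exact period $2\pi i/(t\log q)$. So $t$ is a positive integer.

Let $x^*,y^*$ belong to the twist at $s=\pi i/(t\log q)$. Then
$$\lambda=t(x+x^*),\qquad\lambda^*=t(x-x^*).$$
If $t$ is even, these are integers by Theorem A. If $t$ is odd, we may compute $x^*$ at $s=\pi i/\log q$ instead. This shift leaves $\mu_{2\beta}(\sigma,2s)$ unchanged. So $x\equiv y\equiv x^*\pmod{\mathbb Z}$, and again the labels are integers.

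This settles components that are simply laced or of rank one. Fix any other component, of rank $n$. Pass to the Levi subgroup that it spans and use (μ2). We may then assume that $G$ is absolutely simple and simply connected, and that $M$ has corank $n$. Restriction of scalars only multiplies the labels by a residue degree.

### 6.2. Generic representations and classical groups

Put $\gamma_\alpha=2\beta$ and $k_\alpha=2x$ if $y>0$. Otherwise put $\gamma_\alpha=\beta$ and $k_\alpha=x$. By Theorem A, $k_\alpha$ is a positive integer. Write $h_\alpha=\theta_\alpha\gamma_\alpha$, so that $\log_qq_\alpha=\theta_\alpha k_\alpha$. By Lemma 1(a), the $\gamma_\alpha$ have integral Cartan numbers.

**Lemma 7.** *Let $\alpha,\alpha'$ make an angle $3\pi/4$, with $q_{\alpha*}=1$. Suppose that $k_\alpha=1$, or that $k_\alpha=2$ and $\theta_\alpha$ is an odd integer. Then $\lambda(\alpha)$ divides $2\lambda(\alpha')$ and $2\lambda^*(\alpha')$.*

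*Proof.* Write $h_\alpha=e_1-e_2$ and $\theta=\theta_\alpha$. Integrality of Cartan numbers puts both $h_{\alpha'}$ and $\theta\gamma_{\alpha'}$ in $\{e_2,2e_2\}$. Hence $2\log_qq_{\alpha'}\in\theta\mathbb Z$. If $q_{\alpha'*}>1$, the same argument applies to it at the corresponding twist of $\sigma$.

So $\theta$ divides $2\lambda(\alpha')$ and $2\lambda^*(\alpha')$. This is the claim if $k_\alpha=1$. If $\theta$ is odd, it divides the integers $\lambda(\alpha')$ and $\lambda^*(\alpha')$, which gives the claim for $k_\alpha=2$. ∎

The conclusion of Lemma 7 gives the row $B_n,C_n$ of the table whenever $\alpha$ is one of the roots $\pm e_i\pm e_j$. For $n=2$, either simple root may play this role.

Say that $M$ is of *generic type* if $M_{\rm der}$ is a product of restrictions of scalars of split groups $SL_m$. Then $\sigma$ is generic, so every $x_\gamma$ lies in $\{0,\frac12,1\}$ [Sh, Theorem 8.1]. Theorem A now gives $k_\alpha=1$ for all $\alpha$.

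Whenever all $k_\alpha=1$, we are done. For $B_n$ and $C_n$ use Lemma 7. For $F_4$ and $G_2$, the systems $\{h_\alpha\}$ and $\{\gamma_\alpha\}$ are proportional or dual up to scale. So $\lambda(\text{long})/\lambda(\text{short})$ is $1$ or $2$ for $F_4$, and $1$ or $3$ for $G_2$.

Call $\alpha$ *linear* if its rank-one group comes from $GL_m(B)^2\subset GL_{2m}(B)$, where $B$ is a field or a quaternion algebra over $F$. By [DKV] and [Ta], $y=0$, $q_{\alpha*}=1$ and $x\in\{1,2\}$. If $x=2$, then $m$ is odd and $t$ divides $m$. So Lemma 7 applies to linear roots.

In a classical group, including a quaternionic one, the relative roots $\pm e_i\pm e_j$ that lie in $\Sigma$ are linear. This proves Theorem B for classical groups.

### 6.3. Exceptional groups: preparation

Write $E_6',E_7'$ for the non-split inner forms. Their anisotropic kernels have types $2A_2$ and $3A_1$. By [Ho], the exceptional pairs $(G,M)$ of corank two, not of generic type and with irreducible relative Weyl group, are the following.

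| Weyl group | Pairs |
|---|---|
| $A_2$ | $(E_6,D_4)$ |
| $B_2$ | $(F_4,B_2)$, $({}^2E_6,{}^2A_3)$, $(E_7\text{ or }E_7',D_4A_1)$, $(E_8,D_6)$ |
| $G_2$ | $(E_6',2A_2)$, $(E_7',A_5)$, $(E_8,E_6)$, $(E_7',A_2+3A_1)$, $(E_8,D_4A_2)$ |

For a split group $M$, let $M^+$ be obtained by taking a split $z$-extension and then enlarging the centre to be connected.

**Lemma 8.** *Let $\pi$ be an irreducible representation of a split group $M$. There are a split group $M_0$, with $\hat M_0\subset\hat M$ of maximal rank, and a supercuspidal $\sigma_0$ of $M_0(F)$ having a stable extension to $M_0^+(F)$, such that*
$$D(\pi\times\tau,r)=D(\sigma_0\times\tau,r|_{\hat M_0\times GL_m})$$
*for all supercuspidal $\tau$ and all LS representations $r$ of $M\times GL_m$.*

*Proof.* If $\pi$ is not supercuspidal, pass to its cuspidal support by (2). Otherwise extend it to $M^+$. If the extension is not stable, apply Proposition 4(b), Lemma 2 and (R). Central characters are preserved, so the resulting representation restricts and descends to the corresponding endoscopic group of $M$. By (μ2) this does not change the divisors. Each step lowers the number of roots, so the process stops. ∎

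### 6.4. The pairs of type $B_2$

The weights are $\pm e_1\pm e_2$, $\pm e_i$ and $\pm2e_i$. Put $V=r_{e_1-e_2}$ and $U=r_{e_2}$. In the order of the table, their dimensions are $(5,4)$, $(6,8)$, $(8,16)$ and $(12,32)$. The $r_{2e_i}$ have dimension one, and $\sigma$ attaches characters $\omega_i$ of $F^\times$ to them. Formula (4) applies to all unitary twists of $V$ and $U$.

Let $a(\chi)\in\mathbb Z$ be the number $x$ for $V\otimes\chi$, and put $a=a(1)\ge1$. Below, $x$ refers to $U$. The form on $V$ has similitude character $\omega_1/\omega_2$. In the cases $\dim V\geq 8$ we will use that, by (μ3), this character is trivial and $a(\chi)>0$ forces $\chi^2=1$.

If $a=1$, then $q_{\alpha*}=1$ for the root of $V$, and Lemma 7 applies. Assume $a\ge2$.

**Lemma 9.** *(i) If $a\ge3$, or $a(\chi)\ge2$ for some $\chi\ne1$, then $\varepsilon(U\otimes\chi')=0$ for all unitary $\chi'$.*

*(ii) Otherwise, if $a(\eta)=1$ for the unramified quadratic character $\eta$, then $x\in\{\frac12,\frac32\}$.*

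This lemma finishes type $B_2$. In case (i), the root of $U$ has $h=2e_2$, $k=1$ and labels $(1,1)$, so Lemma 7 applies to it.

Outside case (i), the root of $V$ has $t=1$ and $k=2$. If $a(\eta)=0$, Lemma 7 applies to it. If $a(\eta)=1$, it is short with labels $(3,1)$. The long root then has $h=2e_2$ and label $2x\in\{1,3\}$. Both possibilities are in the table.

*Proof of Lemma 9.* The reflection in $e_2$ fixes $\sigma$, and $r_{e_1+e_2}\cong V\otimes r_{2e_2}$. So $a(\omega_2)=a$. In case (ii) this forces $\omega_2=1$, hence $y=\frac12$ and $x\in\frac12+\mathbb Z$. It therefore suffices in (ii) to show $x<\frac52$.

*The cases $\dim V\le6$.* For $r=V$ and $r=U$ we have
$$\sum_\chi\deg\varepsilon(r\otimes\chi)\le\dim r.$$
For $F_4$ this is Lemma 3. For ${}^2E_6$ it follows from Proposition 4(c) for the splitting field, Lemma 2 and (3). So case (i) cannot occur. In case (ii), the root of $U$ has $t=2$. Hence $2(x^2-\frac14)\le8$, and $x<\frac52$.

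*The cases $\dim V=8,12$.* Apply Proposition 4(a) if necessary, and then Lemma 8.

Suppose first that $M_0$ has a factor $D_j$ with $j\ge4$. Write $V=V_j\oplus V'$, where $V_j$ is the standard representation of that factor. Then $\dim V'\le4$. Since the similitude character is unitary, Proposition 6(a) shows that $V_j$ contributes at most $[0]$ to $\varepsilon(V\otimes\chi)$.

So $V'$ contributes at least $[1]+[0]+[-1]$ to $\varepsilon(V)$. A supercuspidal factor $GL_2$ contributes nothing, and a supercuspidal factor $SO_4$ contributes only at $0$. Hence $j=4$, and $V'$ is a sum of four characters with exponents $1,0,0,-1$. This excludes case (i).

Moreover, $U$ is a sum of half-spin representations of $D_4$ with central exponents $\pm\frac12$. By triality and Proposition 6(a), $\varepsilon(U)$ is supported on $\pm\frac12$. So $x\le\frac32$.

Now suppose that $M_0$ has type $A$, and let $\varphi$ be the parameter of $\sigma_0$. Formula (3) covers all constituents of $V\otimes\mathrm{std}_m$. It also covers all constituents of $U$, for the following reasons.

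- If $\dim V=8$, then $U$ is a half-spin representation tensored with $\mathrm{std}_2$, and we use triality.
- If $\dim V=12$, the constituent $|\cdot|$ of $V\circ\varphi$ puts $\hat M_0$ in a Levi subgroup of type $D_5$. On that subgroup $U$ is a sum of two abelian nilradicals of $E_6$. Its constituents on $\hat M_0$ are therefore of the form $\mathrm{std}\otimes\mathrm{std}$ or $\bigwedge^2$.

If $\dim V=8$, the parameter $\rho_0$ on the factor $A_1$ is discrete. This holds before applying Lemma 8, by supercuspidality or by Proposition 4. It persists because the divisors for $\mathrm{std}_2\otimes\mathrm{std}_m$ determine $\rho_0$.

If $\dim V=12$, apply (4) to $\sigma\times\tau$ for all $\tau$. This gives
$$V\circ\varphi=\bigoplus_\rho\rho\otimes(S_{2x_\rho-1}+S_{2x_\rho-3}+\cdots).\tag{5}$$
Here the $\rho$ are distinct, irreducible and unitary, and they are self-dual by (μ3). By Theorem A and (3) for $\bigwedge^2$, we have $x_\rho\notin\mathbb Z$ exactly when $\rho$ is symplectic. So (5) comes from a discrete orthogonal parameter.

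There are three possibilities.

1. *$a=3$.* Then $V\circ\varphi=S_5+S_3+S_1+\varphi_3$, where $\varphi_3$ takes values in $SO_3$ and has no trivial constituent. So $\varphi_3=\operatorname{Ad}\rho$ with $\rho$ irreducible of dimension two. The spinor $U\circ\varphi$ is a sum of twists of $\rho$, and contains no character.

2. *$a=a(\chi)=2$ for some $\chi\ne1$.* Then $V\circ\varphi$ contains $(1+\chi)\otimes S_2\otimes S_2$. So $U\circ\varphi$ is a sum of unitary twists of representations $S_2\otimes S_2\otimes\rho_i$. If $\dim V=8$, then $\rho_i=\rho_0$. If $\dim V=12$, the complement in $V\circ\varphi$ is $\rho_1\otimes\rho_2$, and $\rho_1,\rho_2$ are discrete by (5). Hence $\varepsilon(U\otimes\chi')$ is a multiple of $S_2^{\otimes3}=S_4+2S_2$. By (4) no $S_d$ is repeated, so it is zero.

3. *Case (ii).* Then $V\circ\varphi=S_3+S_1+\eta+\varphi'$, and all characters in $\varphi'$ are unitary. If $\dim V=8$, the self-dual three-dimensional $\varphi'$ is unitary, and $\rho_0$ has exponents at most $\frac12$. If $\dim V=12$, then by (5) the seven-dimensional $\varphi'$ is unitary apart from at most one summand $\rho\otimes S_2$ with $\dim\rho=2$. In both cases the exponents of $U\circ\varphi$ are at most $1$. By (4), $x-1\le1$. ∎

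### 6.5. The pairs of type $G_2$

**The first three pairs.** The long weights have one-dimensional weight spaces, so they have $t=x=1$. The short weights have $y=0$. They have $t\in\{1,3\}$, because the $h_\alpha$ form a root system. It suffices to prove that they have $x\in\{1,3\}$.

For stable $\sigma$ on $E_6$, this is Proposition 6(a). In the other cases, Proposition 4 transfers $\sigma$ to a split group of type $A$ with discrete parameters. Up to duals and unitary twists, the short weight space becomes the following.

| Source | Group | Representation |
|---|---|---|
| $(E_6',2A_2)$ | $2A_2$ | $\mathrm{std}_3\otimes\mathrm{std}_3$ |
| $(E_7',A_5)$ | $A_5$ | $\bigwedge^2\mathrm{std}_6$ |
| $(E_8,E_6)$ | $3A_2$ | three terms $\mathrm{std}_3\otimes\mathrm{std}_3$ |
| $(E_8,E_6)$ | $A_5A_1$ | $\bigwedge^2\mathrm{std}_6\oplus\mathrm{std}_6\otimes\mathrm{std}_2$ |

Each $\mathrm{std}_3\otimes\mathrm{std}_3$ contributes $0$, $S_1$ or $S_5+S_3+S_1$ to $\varepsilon$. If the $A_5$-parameter is $\rho\otimes S_d$, Schur's lemma leaves the following non-zero contributions.

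| $d$ | $\bigwedge^2\mathrm{std}_6$ | $\mathrm{std}_6\otimes\mathrm{std}_2$ |
|---|---|---|
| $1,2$ | $S_1$ | none |
| $3$ | $S_3$ or $S_5+S_1$ | $S_3$ |
| $6$ | $S_9+S_5+S_1$ | $S_7+S_5$ |

The only non-zero totals of the form (4) are $S_1$ and $S_5+S_3+S_1$. So $x\in\{1,3\}$.

**The last two pairs.** We show that all $k_\alpha=1$. Twice a short weight carries a standard representation of the factor $A_2$. Its divisor vanishes for all twists, since $GL_3\times GL_1$ is not self-associate. So $y=0$, and the $A_2$-parameter $\varphi_3$ is irreducible, also after transfer.

For $(E_7',A_2+3A_1)$, transfer to the split form. Let $\rho_1,\rho_2,\rho_3$ be the discrete parameters on the factors $A_1$. Up to unitary twists, the long weights carry the three products $\rho_i\otimes\rho_j$, and the short weights carry $\rho_i\otimes\rho_j\otimes\varphi_3$. Each of these must contain a character.

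From the long weights, the $\rho_i$ are all irreducible or all twists of $S_2$. The short weights exclude the second possibility. So all exponents vanish, and $x=1$ for every root.

For $(E_8,D_4A_2)$, the simple weights carry $V$ and $V'\otimes\mathrm{std}_3$, where $V,V'$ are distinct eight-dimensional representations of $D_4$. Lemma 3 gives $3x^2\le8$ for the short weight and $x^2\le8$ for the long one.

Suppose the long weight has $x=2$. By Proposition 6(a), the group $M_0$ of Lemma 8 has type $A$. Then $V\circ\varphi$ contains $S_3+S_1$, so $\varphi$ preserves two orthogonal isotropic lines in $V$. All constituents of $V'\circ\varphi$ therefore have dimension at most two. So $(V'\circ\varphi)\otimes\varphi_3$ contains no character, a contradiction.

### 6.6. Exceptional groups, rank at least three

**Type $F_4$.** Outside generic type, the pair is $(E_8,D_4)$ or $(E_7',3A_1)$. The long weights have one-dimensional weight spaces, so $t=x=1$. The short weights have $y=0$ and $t\in\{1,2\}$. They have $x\in\{1,2\}$, by Lemma 3 or by linearity. These give the four entries of the table.

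**Types $B_n$ and $C_n$, $n\ge3$.** Let $\alpha$ be one of the roots $\pm e_i\pm e_j$. It lies in a subsystem $A_2$, which spans a proper Levi subgroup. By §6.3, the relevant simple factor of that subgroup gives a classical pair, a pair of generic type, or $(E_6,D_4)$. In the first two cases $\alpha$ is linear or $k_\alpha=1$, so Lemma 7 applies.

In the last case $\alpha$ carries an eight-dimensional representation of $D_4$, and Lemma 3 gives $tx^2\le8$. Lemma 7 applies unless $t=x=2$. Assume this, so that $\lambda(\alpha)=4$.

Let $\alpha'$ make an angle $3\pi/4$ with $\alpha$. They span a pair $(D_6,D_4)$ or $(E_7,D_4A_1)$. In the first case the weight space of $\alpha'$ has dimension one. In the second, Lemma 9(i) applies. Either way, $h_{\alpha'}$ is a weight of multiplicity one, is shorter than $h_\alpha$, and has labels $(1,1)$. For $n=3$ this is the last row of the table.

Finally, $n>3$ forces $n=4$ and $(G,M)=(E_8,D_4)$. All $24$ eight-dimensional weight spaces then have parameter $(1+\eta)\otimes(S_3+S_1)$, with $\eta$ unramified quadratic. Each weight $c$ of multiplicity one is a difference $b'-b$ of two of these weights, with $r_{b'}\cong r_b\otimes r_c$. Hence $\sigma\circ c\in\{1,\eta\}$ is unramified, and $c$ gives a root in $\Sigma$. The component is then of type $F_4$, a contradiction.

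This proves Theorem B. ∎
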